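\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\Diff}{\mathrm{Diff}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{question}[prop]{Question}
\newtheorem{RL}[prop]{Rescaling Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}

\title{On the Typicality of Positive Metric Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every area-preserving $C^r$-diffeomorphism of a surface with a non-hyperbolic periodic point, $4\le r\le\infty$, is $C^r$-approximated by diffeomorphisms whose metric entropy is positive and stays positive under all $C^4$-small conservative perturbations. Thus the entropy is positive on an open and dense subset of the maps with an elliptic periodic point, where Berger and Turaev obtained a dense subset. This answers a question of Herman, and shows that the Bochi--Ma\~n\'e dichotomy fails in class $C^r$, $r\ge4$, on every surface. In a generic smooth family, the entropy is positive at almost every parameter for which there is an elliptic periodic point. Finally, we prove the real-analytic version of Herman's positive entropy conjecture.
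\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\M$ be a compact surface, possibly with boundary, with a smooth area form $\omega$. Let $\Diff^r_\omega(\M)$ be the space of $C^r$-diffeomorphisms preserving $\omega$, with the $C^r$-topology. The \emph{maximal Lyapunov exponent} and, by the Pesin formula \cite{Pe77}, the \emph{metric entropy} of $f\in\Diff^r_\omega(\M)$, $r\ge2$, are
\[
\lambda(z)=\limsup_{n\to\infty}\frac1n\log\|Df^n(z)\|,\qquad h_\omega(f)=\int_\M\lambda\,\omega .
\]
So $h_\omega(f)>0$ means that the exponentially unstable orbits fill a set of positive area. Numerical experiments suggest the following.

\begin{conj}[Positive entropy conjecture]\label{pec}
A typical area-preserving surface diffeomorphism has positive metric entropy.
\end{conj}

Herman \cite{He98} proposed a weak version: the identity of the closed unit disc $\D$ is a $C^\infty$-limit of maps with positive metric entropy. Berger and Turaev \cite{BT19} proved it. Their main theorem says that the same holds for every $f\in\Diff^\infty_\omega(\M)$ with a non-hyperbolic periodic point. The maps they construct have coinciding stable and unstable manifolds, a property of infinite codimension. Their theorem therefore says nothing about typical maps, and leaves the following questions open.

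\begin{question}[Herman \cite{He98}]\label{q1}
Does the set of maps with positive metric entropy have non-empty interior in $\Diff^\infty_\omega(\D)$?
\end{question}

\begin{question}[Herman \cite{He98}]\label{q2}
Can the maps with zero metric entropy be dense in some non-empty open subset of $\Diff^r_\omega(\M)$?
\end{question}

We say that $f$ has \emph{robustly positive entropy} if $h_\omega$ is bounded below by a positive constant on a neighborhood of $f$ in $\Diff^4_\omega(\M)$. Periodic points are always taken in the interior of $\M$. Our main result is:

\begin{theo}\label{main}
Let $4\le r\le\infty$, and let $f\in\Diff^r_\omega(\M)$ have a non-hyperbolic periodic point. Then every $C^r$-neighborhood of $f$ contains a map with robustly positive entropy. This map can be chosen equal to $f$ outside any given neighborhood of the periodic orbit.
\end{theo}

The proof is local, so the compactness of $\M$ plays no role. A periodic point is \emph{elliptic} if its multipliers are not real. A map is \emph{weakly stable} if it has a neighborhood in $\Diff^r_\omega(\M)$ in which all periodic points of all maps are hyperbolic.

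\begin{coro}\label{cor}
Let $4\le r\le\infty$. The maps with robustly positive entropy
\begin{enumerate}
\item are open and dense among the maps in $\Diff^r_\omega(\M)$ with an elliptic periodic point;
\item form, together with the weakly stable maps, an open and dense subset of $\Diff^r_\omega(\M)$;
\item are open and dense among the maps in $\Diff^r_\omega(\D)$ which are the identity near $\partial\D$.
\end{enumerate}
\end{coro}

So the answer to Question \ref{q1} is positive, and for $r\ge4$ an open set as in Question \ref{q2} can contain only weakly stable maps. Some smoothness is necessary: by the Bochi--Ma\~n\'e theorem \cite{Bo02}, a $C^1$-generic conservative map of a closed surface is Anosov or has zero exponents almost everywhere. Theorem \ref{main}, applied to the identity, shows that this dichotomy is false for $r\ge4$.

Typicality can also be understood in Kolmogorov's sense, through the measure of sets of parameters. We endow the space of $C^\infty$-families $(f_a)_{a\in\R^d}$ in $\Diff^\infty_\omega(\M)$ with the topology of $C^\infty$-convergence on compact sets. KAM circles are defined in Section \ref{s:proof}; they surround every non-degenerate elliptic point.

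\begin{theo}\label{fam}
Let $d\ge1$. For a residual set of families $(f_a)_{a\in\R^d}$, the map $f_a$ has robustly positive entropy for every $a$ such that $f_a$ has a KAM circle, and for Lebesgue almost every $a$ such that $f_a$ has an elliptic periodic point.
\end{theo}

We also obtain the analytic version of Herman's conjecture, proposed by Berger \cite[Conjecture 1.1]{Be21}.

\begin{theo}\label{ana}
For all $R>1$ and $\eta>0$, there is a real-analytic $f\in\Diff^\infty_\omega(\D)$ with robustly positive entropy which extends holomorphically to the ball of radius $R$ in $\mathbb C^2$ and is uniformly $\eta$-close to the identity on this ball.
\end{theo}

Section \ref{s:back} discusses earlier work and what remains open. The proofs occupy Sections \ref{s:proof}--\ref{s:resc}. They do not use the theorem of \cite{BT19}.

\section{Earlier results and remaining problems}\label{s:back}

\subsection{Stochastic islands}
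Conservative Anosov maps have robustly positive entropy, but among closed surfaces they exist only on the torus. Katok \cite{Ka79} obtained examples with positive entropy on every surface by slowing down an Anosov map, and Przytycki \cite{Pr82} obtained examples with elliptic islands. The stochastic islands of \cite{BT19}, and their analytic versions in \cite{Be21}, belong to this line. They are domains bounded by heteroclinic links, and are known to persist only as long as the links do. On the disc, or on a closed surface away from the Anosov maps, we know of no earlier open set of diffeomorphisms with positive metric entropy.

\subsection{The standard map}
A recent preprint by OpenAI \cite{OA26} proves that the Chirikov standard map has positive metric entropy for all large parameters. Slijep\v cevi\'c \cite{Sl26} made the proof effective and obtained the asymptotics of the entropy. These are the works closest to Sections \ref{s:rec}--\ref{s:fold}. We use none of their statements, but several ideas below are found there. In \cite{OA26} one measures the shortfall from the maximal growth of the derivative. One controls it by a product estimate across a stretch of fast growth, and by an estimate on cancellations between past and future. The latter is proved by pairing past and future times of comparable expansion and counting patterns. Covers by short intervals, and the use of a quadratic inequality to conclude, appear in \cite{Sl26}.

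These theorems concern the exact sine family on the torus, and the cancellation estimate of \cite{OA26} rests on excluding an analytic identity between reciprocal cosines. We need a mechanism which survives arbitrary perturbations, and which tolerates a region where nothing is known about the map except bounds on its derivatives. There are two new points.

First, we exclude cancellations by \emph{convexity}. In our model the angle between the stable and the unstable directions is a sum over times, and at most times, past and future alike, the summand is strictly convex. This is an open condition. It may be viewed as a sign condition on the Anosov cocycle, the obstruction to the $C^2$-smoothness of invariant foliations \cite{HK90}.

Second, we prove the product estimate at the \emph{first} times at which growth fails in the past and in the future. This treats all scales at once, and replaces the multiscale balance of \cite{OA26,Sl26} by the short recursion of Section \ref{ss:rec}. The finite-time stable curves that we use go back to Benedicks and Carleson \cite{BC91}.

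\subsection{Universal dynamics and families}
By the work of Turaev \cite{Tu03}, Gonchenko--Turaev--Shilnikov \cite{GST07} and Gelfreich--Turaev \cite{GT10}, a generic map with an elliptic point is \emph{universal}: its renormalized iterations approximate every conservative embedding of the disc. The difficulty overcome in \cite{BT19} is that approximating a stochastic island is not enough. Once an open set of examples is available, approximation is enough. Our Rescaling Lemma is a version with parameters of these universality results. The use of a persistent KAM circle to perturb a whole family at once is due to Asaoka \cite{As17}.

\subsection{What remains open}
We do not prove that positive entropy is open and dense in the whole of $\Diff^r_\omega(\M)$. By Corollary \ref{cor}, only the weakly stable maps are missing. It is conjectured that they are Anosov on closed surfaces and do not exist on the disc, see \cite{BT19}. For these surfaces, this would give Conjecture \ref{pec} on an open and dense set. We also leave open the robustness in the $C^2$ and $C^3$ topologies.

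\section{Proof of the main Theorems}\label{s:proof}

In the plane, \emph{symplectic} means preserving $dx\wedge dy$. As in \cite{Tu03,BT19}, a \emph{renormalized iteration} of $f$ is a map $\Theta^{-1}\circ f^n\circ\Theta|_\D$, $n\ge1$. Here $\Theta$ is a smooth embedding with constant Jacobian of an open disc containing $\D$, and its image contains $f^n(\Theta(\D))$. The following statement is the heart of the paper. It is proved in Sections \ref{s:model}--\ref{s:fold}.

\begin{prop}\label{open}
There are $c>0$ and a $C^4$-open set $\cO$ of symplectic $C^4$-embeddings $\D\to\R^2$, containing a $C^\infty$-embedding, with the following property. Every $F\in\cO$ has a compact invariant set in which the points with $\lambda\ge1$ have area at least $c$.
\end{prop}

\begin{rema}\label{rob}
If $f$ has a renormalized iteration in $\cO$, then so does every $C^4$-close map, with the same $\Theta$ and $n$. Hence $f$ has robustly positive entropy. In particular, every universal map has robustly positive entropy.
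\end{rema}

A \emph{KAM circle} of period $m$ is a smooth circle $C$ in the interior of $\M$ such that $C,\dots,f^{m-1}(C)$ are disjoint and, in smooth symplectic coordinates $(\theta,I)\in\R/\Z\times\R$ near $C=\{I=0\}$,
\[
f^m(\theta,I)=(\theta+\alpha+bI,\,I)+O(I^2),\qquad \alpha\text{ Diophantine},\quad b\ne0 .
\]
An elliptic point is \emph{non-degenerate} if its multipliers are not roots of unity of order at most $4$ and its first Birkhoff coefficient is non-zero. We use three classical facts, see \cite{He83} for the first and \cite{Mo62,Bo86,As17} for the others.

\begin{itemize}
\item[(K1)] Consider a smooth map $(\theta,I)\mapsto(\theta+\alpha(I),I)$ of a closed annulus, with $\alpha'\ne0$. Every $C^4$-close embedding under which each essential Jordan curve meets its image has an essential invariant Jordan curve.
\item[(K2)] If $f$ is $C^\infty$ near a non-degenerate elliptic periodic orbit, then KAM circles accumulate on this orbit.
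\item[(K3)] If $(f_a)$ is a smooth family, a KAM circle of $f_{a_0}$ continues smoothly, with the same $\alpha$, for $a$ in a compact neighborhood $\cA'$ of $a_0$. For every $\nu$, the coordinates can be chosen, smoothly in $a\in\cA'$, so that
\[
f_a^m(\theta,I)=(\theta+\alpha+N_a'(I),\,I)+O(I^\nu),
\]
where $N_a$ is a polynomial with $N_a(0)=N_a'(0)=0\neq N_a''(0)$.
\end{itemize}

The second ingredient is proved in Section \ref{s:resc}, together with Theorem \ref{ana}.

\begin{RL}\label{RL}
Let $(f_a)_{a\in\R^d}$, $d\ge0$, be a family such that $f_{a_0}$ has a KAM circle $C$, and which is $C^\infty$ near the orbit of $C$. Let $U$ be a neighborhood of $C$. Then there is a compact neighborhood $\cA$ of $a_0$ with the following property. There are families $(\Phi_a)$ in $\Diff^\infty_\omega(\M)$, supported in $U$ and arbitrarily $C^\infty$-close to the identity, such that $\Phi_a\circ f_a$ has a renormalized iteration in $\cO$ for every $a\in\cA$.
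\end{RL}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
A small local perturbation makes the periodic point elliptic. If $r<\infty$, we then make $f$ of class $C^\infty$ near its orbit by smoothing local generating functions. A small change of the $3$-jet makes the point non-degenerate. Theorem \ref{main} now follows from (K2), the Rescaling Lemma with $d=0$, and Remark \ref{rob}.

Having robustly positive entropy, having an elliptic point, and being weakly stable are open properties. A map which is not weakly stable is a limit of maps with a non-hyperbolic periodic point. A map which is the identity near $\partial\D$ has non-hyperbolic fixed points in the interior. This gives Corollary \ref{cor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fam}]
Let $\cA$ range over the closed balls of $\R^d$ with rational center and radius, and let $j\ge1$. Let $\mathcal P_\cA$ be the set of families such that $f_a$ has robustly positive entropy for all $a\in\cA$. Let $\mathcal N_{\cA,j}$ be the set of families such that $f_a$ has a non-degenerate elliptic point for a set of $a\in\cA$ of measure greater than $\mathrm{Leb}(\cA)-1/j$. These sets are open, by compactness and inner regularity. So the families which lie on none of their boundaries form a residual set. Take such a family.

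If $f_{a_0}$ has a KAM circle, the Rescaling Lemma shows that the family lies in the closure of $\mathcal P_\cA$ for some $\cA\ni a_0$. Hence it lies in $\mathcal P_\cA$.

If $f_{a_0}$ has an elliptic point, this point has an elliptic continuation over a neighborhood of some $\cA\ni a_0$. Take symplectic charts centered at the continuation. Compose $f_a$ with a localized map close to the identity which fixes the origin of the chart and has there a $3$-jet $J$ independent of $a\in\cA$. For each $a$, the jets $J$ giving a degenerate point lie in a proper analytic subset. By Fubini's theorem, almost every $J$ gives a non-degenerate point for almost every $a\in\cA$. So the family lies in the closure of each $\mathcal N_{\cA,j}$, hence in each $\mathcal N_{\cA,j}$. By (K2), $f_a$ has a KAM circle for almost every $a\in\cA$. Countably many such balls cover the parameters with an elliptic point.
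\end{proof}

\section{A robustly chaotic map of the disc}\label{s:model}

\subsection{A criterion for positive entropy}
Throughout Sections \ref{s:model}--\ref{s:fold}, $|E|$ is the Lebesgue measure of a set $E$, and
\[
\delta=10^{-9},\qquad\varepsilon=\delta^6,\qquad Q=[0,1]^2,\qquad Q_\varepsilon=[\varepsilon,1-\varepsilon]^2 .
\]
Given $\Lambda\ge10$ and $L>1$, we put
\[
K=\Lambda L,\qquad v(x)=Le^x,\qquad A(x,y)=\begin{pmatrix}v(x)&-1\\1&0\end{pmatrix}.
\]
What matters about $v$ is that $1/v$ is strictly convex. Let $\iota(x,y)=(y,x)$ and $\check f=\iota\circ f^{-1}\circ\iota$.

\begin{defi}
A symplectic $C^4$-diffeomorphism $f$ between two neighborhoods of a compact set $\Omega\subset\R^2$ is \emph{$(\Lambda,L)$-admissible} if:
\begin{itemize}
\item[$(H_1)$] $f(\Omega)=\Omega$, $Q\subset\Omega$ and $|\Omega|\le1+\varepsilon$;
\item[$(H_2)$] $\|D^kf\|\le K^k$ and $\|D^kf^{-1}\|\le K^k$ on $\Omega$, for $1\le k\le4$;
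\item[$(H_3)$] for $g=f$ and $g=\check f$, at every point of $Q\cap g^{-1}(Q)$, the matrix function $Dg-A$ and its derivatives of orders $1$ and $2$ have norm at most $K^{-10}$.
\end{itemize}
\end{defi}

Note that $\check f$ is then admissible on $\iota(\Omega)$. No cone condition is required outside $Q$.

\begin{theo}\label{crit}
Let $\Lambda\ge10$ and let $L$ be large enough, depending on $\Lambda$. If $f$ is $(\Lambda,L)$-admissible, then for all $z\in\Omega$ outside a set of area at most $100\delta^4$,
\[
\|Df^n(z)\|\ge K^{0.9n}\qquad\text{for all }n\ge0 .
\]
\end{theo}

\subsection{Proof of Proposition \ref{open}}
Take $\rho>0$ with $(1+3\rho)(1+5\rho)\le1+\varepsilon$. Put $\ell=1+3\rho$ and $Q^+=[-\rho,1+\rho]^2$. Consider the symplectic polar coordinates
\[
\Pi(x,y)=\sqrt{\ell(x+2\rho)/\pi}\;\big(\cos(2\pi y/\ell),\,\sin(2\pi y/\ell)\big),\qquad x>-2\rho .
\]
Let $D\subset D'$ be the open discs bounded by the circles $\Pi\{x=1+2\rho\}$ and $\Pi\{x=1+3\rho\}$. Then $\Pi$ embeds $Q^+$ in $D$, and $|D'|\le1+\varepsilon$. Let $R(x,y)=(1-y,x)$ be the quarter turn of $Q^+$.

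Two symplectic embeddings of a closed square in an open disc differ by a compactly supported symplectic diffeomorphism of this disc. This is a standard consequence of isotopy extension and Moser's theorem on volume forms \cite{DM90}. Hence there are compactly supported symplectic diffeomorphisms $\Xi$ and $G$ of $\R^2$, with $G$ supported in $D$, such that $\Xi=\Pi$ and $G\circ\Pi=\Pi\circ R$ on $Q^+$.

Take a smooth function $\phi_1$ supported in $(-2\rho,1+2\rho)$ and equal to $e^x$ on $[-\rho,1+\rho]$. Take a non-zero smooth function $\phi_2$ supported in $(1+2\rho,1+3\rho)$. Define symplectic diffeomorphisms of the plane by
\[
T_L:\Pi(x,y)\mapsto\Pi\big(x,\,y-L\phi_1(x)+\phi_2(x)\big),\qquad F_L=\Xi^{-1}\circ G\circ T_L\circ\Xi .
\]
Only $T_L$ depends on $L$. So there is $\Lambda\ge10$ such that $\|D^kF_L^{\pm1}\|\le\frac12(\Lambda L)^k$ for $1\le k\le4$ and all $L>1$. Fix $L$ as in Theorem \ref{crit}.

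If $z$ and $F_L(z)$ lie in the interior of $Q^+$, then $T_L(\Pi(z))=\Pi(R^{-1}F_L(z))$. Hence, near $z$,
\[
F_L(x,y)=(Le^x-y+\mathrm{const},\;x).
\]
A map of this form has derivative $A$ and is unchanged by the operation $f\mapsto\check f$.

Let $\mathbb B$ be a closed round disc whose interior contains the closure of $\Xi^{-1}(D')$. Let $F:\mathbb B\to\R^2$ be symplectic and $C^4$-close to $F_L$. On a closed annulus in $\Xi^{-1}(D'\setminus D)$ where $\phi_2'\neq0$, the map $F_L$ is an integrable twist. Each essential Jordan curve of this annulus meets its image under $F$, as both bound the same area. By (K1), $F$ has an invariant closed Jordan domain $\Omega$ with $\Xi^{-1}(D)\subset\Omega\subset\Xi^{-1}(D')$. This gives $(H_1)$. Conditions $(H_2)$ and $(H_3)$ hold when $F$ is close enough to $F_L$, since $Q$ lies in the interior of $Q^+$. So Theorem \ref{crit} applies to all such $F$. An affine conjugacy taking $\mathbb B$ to $\D$ gives the set $\cO$. \qed

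\section{Propagation of expansion}\label{s:rec}

Here we reduce Theorem \ref{crit} to two estimates. Until the end of Section \ref{s:fold}, $\Lambda$ is fixed, $L$ is large and $f$ is admissible. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $L\to\infty$. They may depend on $\Lambda$, but are uniform in $f$, in the points and in the times.

\subsection{The derivative along an orbit}
For $z\in\Omega$ write $z_i=f^i(z)=(x_i,y_i)$ and $P_i=Df(z_i)$. Step $i$ is \emph{regular} if $z_i,z_{i+1}\in Q$. In this case $\|D^kf(z_i)\|\le K$ for $1\le k\le3$, by $(H_3)$. A matrix $P$ of determinant one has singular values $\|P\|^{\pm1}$; in particular $\|P^{-1}\|=\|P\|$. Let $e_1,e_2$ be the standard basis, and let $\cC$ be the cone of vectors $u\cdot(1,\beta)$ with \emph{slope} $|\beta|\le1$.

\begin{lemm}\label{cone}
Assume that step $0$ is regular.
\begin{itemize}
\item[(a)] If $w\in\cC$, then $P_0w\in\cC$ has slope $O(1/L)$ and $|P_0w|\ge L|w|/2$. For any $w$, if $|P_0w|\ge K^{1/2}|w|$, then $P_0w\in\cC$.
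\item[(b)] If $\|Df^j(z)\|\ge K^{0.9j}$ for $0\le j\le n$, then $|Df^n(z)w|\ge\frac12\|Df^n(z)\|\,|w|$ for all $w\in\cC$.
\end{itemize}
\end{lemm}
\begin{proof}
Part (a) is immediate from $(H_3)$. For (b), let $n\ge1$ and let $\xi_j$ be a unit vector most contracted by $Df^j(z)$. Applying $Df$ and $Df^{j+1}$ respectively, we get
\[
|\det(e_2,\xi_1)|=O(1/L),\qquad|\det(\xi_j,\xi_{j+1})|\le\frac K{\|Df^j\|\,\|Df^{j+1}\|}\le K^{0.1-1.8j}\quad(1\le j<n).
\]
So $\xi_n$ makes an angle $o(1)$ with the vertical. Hence $|w|/2\le|\det(w,\xi_n)|\le|Df^nw|/\|Df^n\|$.
\end{proof}

For $w\ne0$, let $w^*$ be the vector orthogonal to $w$ with $\det(w,w^*)=1$; its length is $1/|w|$. Given $w_0\neq0$, put $w_i=Df^i(z)w_0$ for $i\in\Z$. Since $\det P_i=1$, we have $P_iw_i^*=w_{i+1}^*-\sigma_iw_{i+1}$, where
\begin{equation}\label{sigma}
\sigma_i=-\frac{\langle P_iw_i^*,w_{i+1}\rangle}{|w_{i+1}|^2},\qquad|\sigma_i|\le\frac K{|w_i|\,|w_{i+1}|}.
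\end{equation}
By induction,
\begin{equation}\label{sn}
Df^n(z)\,(w_0^*+s_nw_0)=w_n^*,\qquad\text{where }s_n=\sigma_0+\dots+\sigma_{n-1}.
\end{equation}
Thus $s_n$ describes a stable direction of order $n$.

\begin{lemm}\label{formula}
Let $\varphi(\beta)=\beta/(1+\beta^2)$. For $w_i=u\cdot(1,\beta)$ we have
\[
\sigma_i=u^{-2}\Big(\varphi(\beta)+\frac1{v(x_i)}+\chi(z_i,\beta)\Big),
\]
with a function $\chi$ depending only on $f$. If step $i$ is regular and $|\beta|\le1$, then at $(z_i,\beta)$ the derivatives of $\chi$ of orders $1$ and $2$ are $O(L^{-2})$, and $\chi=O(|\beta|L^{-2}+L^{-3})$.
\end{lemm}
\begin{proof}
By homogeneity we may take $u=1$. With $A$ in place of $Df$, formula \eqref{sigma} gives
\[
\frac{(v\beta+1)(v-\beta)+\beta}{(1+\beta^2)(1+(v-\beta)^2)}=\varphi(\beta)+\varphi(v-\beta).
\]
By $(H_3)$, passing to $Df$ changes the $2$-jet of this function by $O(K^{-9})$. Finally, $\varphi(v-\beta)=\frac1v+\frac\beta{v(v-\beta)}+O(L^{-3})$ in the $C^2$-norm.
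\end{proof}

\subsection{Two estimates}
For $i\le j$ define the \emph{shortfall}
\[
\Delta(i,j)=(j-i)-\log_K\|Df^{j-i}(z_i)\|\in[0,j-i].
\]
Moving an endpoint by one changes it by at most $2$. A point $z\in\Omega$ is \emph{clean} if
\[
\#\{i:\ |i|\le n,\ z_i\notin Q_\varepsilon\}\le\delta n\qquad\text{for all }n\ge0 .
\]
A clean point has $z_i\in Q_\varepsilon$ for $|i|<1/\delta$. So, by Lemma \ref{cone}(a), it satisfies
\begin{equation}\label{short}
\Delta(0,n)\le n\log_K(2\Lambda)\le\delta n\qquad\text{for }0\le n<1/\delta .
\end{equation}
Let $S_0$ be the set of points which are not clean, and let
\[
S_N=S_0\cup\{z:\ \Delta(0,n)>n/10\text{ for some }1\le n\le N\}.
\]
These sets increase with $N$. To prove Theorem \ref{crit} it suffices to show that $|S_N|\le100\delta^4$ for all $N$.

We use the maximal ergodic inequality: for measurable $E\subset\Omega$ and $c>0$,
\begin{equation}\label{max}
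\big|\{z:\ \#\{0\le i<n:z_i\in E\}\ge cn\text{ for some }n\ge1\}\big|\le|E|/c,
\end{equation}
and likewise for $f^{-1}$. If $z$ is not clean, then for some $n$ one of the intervals $[0,n]$, $[-n,0]$ contains at least $\delta(n+1)/4$ times spent outside $Q_\varepsilon$. As $|\Omega\setminus Q_\varepsilon|\le5\varepsilon$, we get
\begin{equation}\label{S0}
|S_0|\le40\delta^5 .
\end{equation}

Next we record much smaller losses of growth. Put
\begin{align*}
B_N^+&=\{z\text{ clean}:\ \Delta(0,n)>\delta n\text{ for some }1\le n\le N\},\\
\hat B_N^+&=\{z\in\Omega:\ \Delta(0,n)\ge\delta n/2\text{ for some }1\le n\le N\}.
\end{align*}
Define $B_N^-$ and $\hat B_N^-$ in the same way with $\Delta(-n,0)$.

\begin{lemm}\label{hat}
$|\hat B_N^\pm|\le8|S_N|/\delta$.
\end{lemm}
\begin{proof}
Let $1\le i\le n\le N$ and $z_i\notin S_N$. Steps $i-1$ and $i$ are regular, and Lemma \ref{cone}(b) applies at $z_i$. Hence
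\[
\|Df^{n-i+1}(z_{i-1})\|\ge|Df^{n-i}(z_i)P_{i-1}e_1|\ge\tfrac L4\|Df^{n-i}(z_i)\| ,
\]
so $\Delta(i-1,n)-\Delta(i,n)\le\log_K(4\Lambda)\le\delta/4$. For the other $i$ this difference is at most $2$. Summing,
\[
\Delta(0,n)\le\delta n/4+2\,\#\{1\le i\le n:z_i\in S_N\}.
\]
So a shortfall of at least $\delta n/2$ on $[0,n]$, or on $[-n,0]$, requires $\delta n/8$ visits to $S_N$. We conclude by \eqref{max}.
\end{proof}

The first estimate, proved in Section \ref{s:prod}, says that losses in the past and in the future are nearly independent.

\begin{prop}\label{prod}
$|B_N^+\cap B_N^-|\le18\,|\hat B_N^+|\,|\hat B_N^-|$ for all $N$.
\end{prop}

Let $p,q\ge1$ and $n=p+q\ge1/\delta$. A \emph{$(p,q)$-fold} is a clean point such that
\[
\Delta(-p,0)\le5\delta n,\qquad\Delta(0,q)\le5\delta n,\qquad\Delta(-p,q)>n/10 .
\]
At a fold, the future cancels part of the growth accumulated in the past. The second estimate is proved in Section \ref{s:fold}.

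\begin{prop}\label{fold}
The set of $(p,q)$-folds has area at most $K^{-(p+q)/30000}$.
\end{prop}

\subsection{Proof of Theorem \ref{crit}}\label{ss:rec}
Put $\Sigma=S_0\cup(B_N^+\cap B_N^-)$. Let $z\in S_{N+1}$ be clean, and take $n\le N+1$ with $\Delta(0,n)>n/10$. By \eqref{short}, $n\ge1/\delta$. We claim that either $\#\{0\le i<n:z_i\in\Sigma\}\ge\delta n$, or $z_s$ is an $(s,n-s)$-fold for some $0<s<n$.

Assume that the first alternative fails, and let $\mathcal T=\{0<i<n:z_i\notin\Sigma\}$. Consecutive elements of $\mathcal T\cup\{0,n\}$ differ by at most $\delta n+1\le2\delta n$. For $i\in\mathcal T$ the point $z_i$ is clean, and both $i$ and $n-i$ are at most $N$. So
\[
\Delta(0,i)\le\delta n\qquad\text{or}\qquad\Delta(i,n)\le\delta n .
\]
Let $s$ be the first element of $\mathcal T$ with $\Delta(s,n)\le2\delta n$. It exists, since the last element of $\mathcal T$ qualifies. Its predecessor $t$ in $\mathcal T\cup\{0\}$ has $\Delta(0,t)\le\delta n$. Hence $\Delta(0,s)\le\delta n+2(s-t)\le5\delta n$, which proves the claim.

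By \eqref{max}, Proposition \ref{fold} and the invariance of area,
\[
|S_{N+1}|\le|S_0|+\frac{|\Sigma|}\delta+\sum_{n\ge1/\delta}nK^{-n/30000}.
\]
The sum is $o(1)$. By \eqref{S0}, Proposition \ref{prod} and Lemma \ref{hat}, we obtain
\[
|S_{N+1}|\le50\delta^4+1152\,\delta^{-3}|S_N|^2 .
\]
Since $1152\cdot10^4\,\delta<50$, induction gives $|S_N|\le100\delta^4$ for all $N$. \qed

\section{Near independence of the past and the future}\label{s:prod}

We prove Proposition \ref{prod} by covering $B_N^+$ efficiently with nearly vertical strips, and $B_N^-$ with nearly horizontal ones.

\subsection{Stable curves of finite order}
Here we take $w_0=e_1$, and regard $w_j,\sigma_j,s_j$ as functions of the initial point $\zeta$. For $n\ge2$ let
\[
U_n=\{\zeta:\ \zeta,\zeta_1,\zeta_2\in Q\text{ and }|w_j(\zeta)|\ge K^{0.9j}\text{ for }1\le j\le n\},
\]
and consider the vector field $Z_n=(s_n,1)$.

\begin{lemm}\label{field}
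On $U_n$, for $1\le j\le n$, we have $|s_n-s_j|\le2K^{0.1-1.8j}$ and
\[
|s_j|+\|Ds_j\|=o(1),\qquad|Df^jZ_n|=o(1),\qquad|Dw_j\cdot Z_n|=o(|w_j|).
\]
\end{lemm}
\begin{proof}
By \eqref{sigma}, $|\sigma_j|\le K^{0.1-1.8j}$ for $j<n$, which gives the first bound. By $(H_2)$ and induction, $\|D^2f^j\|\le2K^{2j}$. Hence $\|Dw_j\|\le2K^{1.1j}|w_j|$. The maps $w\mapsto w^*$ and $w\mapsto w/|w|^2$ have derivatives of norm $|w|^{-2}$. So, for $j<n$,
\[
\|D\sigma_j\|\le\frac K{|w_j||w_{j+1}|}\Big(\frac{\|DP_j\|}K+\frac{\|Dw_j\|}{|w_j|}+\frac{\|Dw_{j+1}\|}{|w_{j+1}|}\Big)\le5K^{1.2-0.7j}.
\]
The sum of these bounds over $j\ge2$ is $o(1)$. Steps $0$ and $1$ are regular, so $\|DP_1\|\le K^2$, $\|Dw_1\|\le K$ and $\|Dw_2\|\le2K^3$. This gives $\|D\sigma_1\|\le5K^{-0.5}$. Lemma \ref{formula} gives $|\sigma_0|+\|D\sigma_0\|=O(1/L)$. Thus $|s_j|+\|Ds_j\|=o(1)$.

By \eqref{sn}, $Df^jZ_n=w_j^*+(s_n-s_j)w_j$. Its length is at most $K^{-0.9j}+2K^{0.1-0.8j}=o(1)$.

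Finally, differentiate the identity $Df^jZ_j=w_j^*$ with respect to $x$. By the symmetry of $D^2f^j$ we get $Dw_j\cdot Z_j=\partial_x(w_j^*)-(\partial_xs_j)w_j$. Therefore
\[
\frac{|Dw_j\cdot Z_n|}{|w_j|}\le\frac{\|Dw_j\|}{|w_j|^3}+\|Ds_j\|+|s_n-s_j|\frac{\|Dw_j\|}{|w_j|}\le2K^{-0.7j}+o(1)+4K^{0.1-0.7j}.\qedhere
\]
\end{proof}

For $z\in B_N^+$, let $n(z)$ be the first $n$ with $\Delta(0,n)>\delta n$. By \eqref{short}, $n(z)\ge1/\delta$. Put $\rho_n=K^{-1.5n}$.

\begin{lemm}\label{strip}
Let $z\in B_N^+$ and $n=n(z)$. The integral curve of $Z_n$ through $z$ contains a graph $x=\Gamma_z(y)$, $0\le y\le1$, with $|\Gamma_z'|\le1/2$. The strips
\[
V_z(\rho)=\{(x,y):\ 0\le y\le1,\ |x-\Gamma_z(y)|\le\rho\}
\]
satisfy $V_z(10\rho_n)\subset U_n\cap\hat B_N^+$.
\end{lemm}
\begin{proof}
By minimality, $\Delta(0,j)\le\delta j$ for $j<n$, and so $\Delta(0,n)\le\delta n+2\le3\delta n$. By Lemma \ref{cone}(b), $|w_j(z)|\ge\frac12K^{(1-3\delta)j}$ for $j\le n$. Also $z,z_1,z_2\in Q_\varepsilon$.

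Follow the integral curve from $z$, with $y\in[0,1]$. As long as it stays in $U_n$, Lemma \ref{field} shows that $x$, $\zeta_1$ and $\zeta_2$ move by $o(1)$, and each $|w_j|$ changes by a factor $1+o(1)$. So the curve cannot leave $U_n$ before reaching $y=0$ and $y=1$.

A further horizontal displacement of at most $10\rho_n$ moves $\zeta,\zeta_1,\zeta_2$ by $o(1)$. It changes $w_j$, $1\le j\le n$, by at most $20K^{2j-1.5n}\le20K^{0.5j}=o(|w_j|)$. Hence $V_z(10\rho_n)\subset U_n$. On this strip, Lemma \ref{cone}(b) gives
\[
\|Df^n(\zeta)\|\le2|w_n(\zeta)|\le4\|Df^n(z)\| .
\]
So the shortfall of $\zeta$ on $[0,n]$ is at least $\delta n-\log_K4\ge\delta n/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prod}}
Let $z,z'\in B_N^+$ with $n=n(z)\le n'=n(z')$, and assume that $V_z(\rho_n)$ meets $V_{z'}(\rho_{n'})$. Then $|\Gamma_z-\Gamma_{z'}|\le2\rho_n$ at some height. As long as this difference is at most $10\rho_n$, Lemmas \ref{field} and \ref{strip} give
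\[
|\Gamma_z'-\Gamma_{z'}'|\le o(1)\cdot10\rho_n+2K^{0.1-1.8n}\le\rho_n .
\]
So the difference is at most $3\rho_n$ at all heights, and $z'\in V_z(3\rho_n)$.

For $n=1,\dots,N$ in turn, select a maximal collection of strips $V_z(\rho_n)$ with $n(z)=n$ which are disjoint from each other and from those already selected. We obtain finitely many disjoint strips in $\hat B_N^+$. Their half-widths $r_i$ therefore satisfy $\sum2r_i\le|\hat B_N^+|$. By the previous paragraph, the strips with the same axes and half-widths $3r_i$ cover $B_N^+$.

The same argument for $\check f$ covers $B_N^-$ by strips $|y-\check\Gamma_j(x)|\le3r_j'$, with $|\check\Gamma_j'|\le1/2$ and $\sum2r_j'\le|\hat B_N^-|$. Let $\Gamma_i$ be the axis of the $i$-th vertical strip. The map $(x,y)\mapsto(x-\Gamma_i(y),\,y-\check\Gamma_j(x))$ is injective on $Q$, with Jacobian at least $1/2$. So the two corresponding covering strips meet in area at most $72r_ir_j'$. Summing over $i$ and $j$ proves the proposition. \qed

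\section{Scarcity of folds}\label{s:fold}

In this Section we prove Proposition \ref{fold}. We fix $p,q$ with $n=p+q\ge1/\delta$.

\subsection{Reduction to a line}
Let $z$ be a $(p,q)$-fold. From $K^{0.9n}>\|Df^n(z_{-p})\|\ge K^{q-5\delta n-p}$ we get $p\ge0.04n$. Likewise $q\ge0.04n$.

Fix three unit vectors whose directions make mutual angles $\pi/3$. One of them, $w_0$, makes an angle of at least $\pi/6$ with the most contracted directions of both $Df^q(z)$ and $Df^{-p}(z)$. Then
\begin{equation}\label{grow}
|w_q|\ge K^{q-6\delta n},\qquad|w_{-p}|\ge K^{p-6\delta n}.
\end{equation}
Let $\check s_p$ be the quantity \eqref{sn} for the map $\check f$, the point $\iota z$ and the vector $\iota w_0$. As $(\iota w)^*=-\iota(w^*)$, we have $Df^{-p}(z)(w_0^*-\check s_pw_0)=w_{-p}^*$. Hence
\[
Df^n(z_{-p})\,w_{-p}^*=w_q^*-(s_q+\check s_p)w_q .
\]
The two terms on the right are orthogonal, so
\begin{equation}\label{match}
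|s_q+\check s_p|\le\frac{K^{0.9n}}{|w_q|\,|w_{-p}|}\le K^{-0.09n}.
\end{equation}
The plus sign in \eqref{match} is essential: the convexity of the past and that of the future will add up.

Now fix $w_0$ and a line $z(t)=z(0)+tw_0$. Along it, $w_i=dz_i/dt$. Let $E$ be the set of $t$ such that $z(t)$ is clean and satisfies \eqref{grow} and \eqref{match}. It lies in an interval of length $2$. By Fubini's theorem, it suffices to prove that
\begin{equation}\label{goal}
|E|\le3\cdot804^n\,(4K^{-1/4})^{n/5000}.
\end{equation}

For $t\in E$ and $1\le i\le q$, define the cost
\[
c_i=1-\log_K\frac{|w_i|}{|w_{i-1}|}+\mathbf 1_{\{z_i\notin Q_\varepsilon\}}\ \ge0 .
\]
The total cost is at most $7\delta n$. A time $j\in[1,q]$ is \emph{calm} at $t$ if the average cost is at most $1/1000$ on every interval of integers in $[1,q]$ containing $j$. The other times are covered by intervals of larger average, and we may take a subcover of multiplicity at most $2$. So at most $14000\,\delta n$ times are not calm. If $j\in[10,0.03n]$ is calm, then:
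\begin{itemize}
\item[(C1)] $|w_i|\le K^{-0.9(j-i)}|w_j|$ for $0\le i\le j$;
\item[(C2)] $z_i\in Q_\varepsilon$ and $|w_i|\ge K^{0.9}|w_{i-1}|$ for $j-4\le i\le j+53$;
\item[(C3)] $|w_i|\ge K^{0.9(i-j-l)}|w_{j+l}|$ for $0\le l\le51$ and $j+l\le i\le q$.
\end{itemize}
\emph{Backward calm} times $j'\in[1,p]$ are defined in the same way, using $\check f$.

\subsection{Convexity}
The early part of the orbit may contribute anything to the second derivative of $s_q$. The next lemma says that on a small interval this contribution is nearly constant, and that each later step adds a definite positive amount.

\begin{lemm}\label{convex}
Let $j\in[10,0.03n]$ be calm at $t_0\in E$, and put $W=|w_j(t_0)|$. There are a number $\kappa$ and, for each $l\in\{8,51\}$, a $C^2$-function $g_l$ on $I_l=\{|t-t_0|\le K^{-l-0.1}/W\}$ such that
\[
\kappa+l/3\le L\,g_l''\le\kappa+2l\quad\text{on }I_l,
\]
and $|s_q(t)-g_l(t)|=O(K^{-2l-3}W^{-2})$ for all $t\in I_l\cap E$ at which $j$ is calm.
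\end{lemm}
\begin{proof}
Replace $t$ by $W(t-t_0)$ and $w_0$ by $w_0/W$. This multiplies $\sigma_i$ and $s_i$ by $W^2$ and leaves their second derivatives unchanged. So we may assume that $t_0=0$ and $W=1$. Then $|w_0|\le1$ by (C1), and $z(t)\in Q$ for $|t|\le K^{-2}$.

\smallskip
\emph{Step 1: distortion up to time $j$.} Put $\ell_i=2K^{-0.9(j-i)}$. We claim that for $|t|\le K^{-2}$, $0\le i\le j$ and $1\le k\le4$,
\begin{equation}\label{dist}
\frac12\le\frac{|w_i(t)|}{|w_i(0)|}\le2,\qquad|z_i^{(k)}(t)|\le K^{k-1}\ell_i^k .
\end{equation}
Consider the largest subinterval around $0$ on which the first inequalities hold for all $i\le j$. There, the second holds for $k=1$ by (C1), and for $k\ge2$ by induction on $i$. Indeed $z_0^{(k)}=0$, and $z_{i+1}^{(k)}$ is a sum of at most $15$ terms $D^mf(z_i^{(k_1)},\dots,z_i^{(k_m)})$ with $k_1+\dots+k_m=k$. Each term has length at most $K^k\ell_i^k=K^{0.1k}\ell_{i+1}^k$, and $15K^{0.1k}\le K^{k-1}$.

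Since $|w_i(0)|\ge K^{-(j-i)}$, we get $|w_i'|\le K\ell_i^2\le4K|w_i(0)|$. So $w_i$ varies by at most $4|w_i(0)|/K$, and the subinterval is the whole interval. This proves \eqref{dist}.

\smallskip
\emph{Step 2: the times before $j$.} Let $d=j-i\ge1$ and $b=K^{2-0.8d}$. We have $|w_i|\ge K^{-d}/2$ and $|w_{i+1}|\ge K^{1-d}/2$. By \eqref{dist} and $(H_2)$, for $k\le3$,
\[
|w_i^{(k)}|=O(b^k|w_i|),\qquad|w_{i+1}^{(k)}|=O(b^k|w_{i+1}|),\qquad\|P_i^{(k)}\|=O(b^kK).
\]
The maps $w\mapsto w^*$ and $w\mapsto w/|w|^2$ are homogeneous of degree $-1$. So \eqref{sigma} gives
\[
|\sigma_i'''|=O\Big(\frac{Kb^3}{|w_i||w_{i+1}|}\Big)=O(K^{6-0.4d}).
\]
Summing over $d$, we get $|s_j'''|\le K^6$. Put $\kappa=Ls_j''(0)$. As $l\ge8$, we have $Ls_j''=\kappa+o(1)$ on $I_l$.

\smallskip
\emph{Step 3: the times from $j$ to $j+l$.} On $I_l$ we have $|w_i|\le2K^l$ for $0\le i\le j+l$. So, by (C2), $z_i(t)\in Q$ for $j-4\le i\le j+l$. By (C2) and \eqref{dist}, $|w_{j-3}|\ge\frac14K^{0.9}|w_{j-4}|$. Lemma \ref{cone}(a) shows that $w_{j-3}\in\cC$. It then shows that for $j-2\le i\le j+l$ the vector $w_i$ has slope $O(1/L)$, and $|w_i|\ge L|w_{i-1}|/2$. Put
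\[
b_i=\max\Big(\frac{|z_i''|}{|w_i|^2},\ \Big(\frac{|z_i'''|}{|w_i|^3}\Big)^{1/2}\Big).
\]
By \eqref{dist}, $b_{j-3}\le K^2$. The steps $i\in[j-3,j+l)$ are regular, so the chain rule gives $b_{i+1}=O((1+b_i)/L)$. Thus $b_i=O(1/L)$ for $j\le i\le j+l$.

For these $i$, write $w_i=u\cdot(1,\beta)$, so that $u=x_i'$. Then
\[
\beta=O(L^{-1}),\qquad\beta',\ u'/u=O(|u|L^{-1}),\qquad\beta'',\ u''/u=O(u^2L^{-2}).
\]
Put $\bar\sigma_i=u^{-2}\big(\varphi(\beta)+1/v(x_i)\big)$. When we differentiate it twice, all terms are $O(L^{-2})$ except $u^{-2}(1/v)''(x_i)\,u^2$. Therefore
\[
\bar\sigma_i''=e^{-x_i}/L+O(L^{-2}).
\]
For $i<j+l$ the step is regular, and Lemma \ref{formula} gives $\sigma_i''=\bar\sigma_i''+O(L^{-2})$. Step $j+l$ need not be regular on all of $I_l$, so we define
\[
g_l=s_{j+l}+\bar\sigma_{j+l}.
\]
Then $Lg_l''=\kappa+\sum_{i=j}^{j+l}e^{-x_i}+o(1)$ with $x_i\in[0,1]$. This gives the bounds on $g_l''$.

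\smallskip
\emph{Step 4: the remaining times.} Let $j$ be calm at $t\in I_l\cap E$, and put $m=j+l$. By (C2), steps $m$ and $m+1$ are regular at $t$, and $w_m,w_{m+1}$ have slopes $O(1/L)$. By Lemma \ref{formula},
\[
|\sigma_m-\bar\sigma_m|+|\sigma_{m+1}|=O(L^{-3}|w_m|^{-2}).
\]
By \eqref{sigma} and (C3), $\sum_{m+2\le i<q}|\sigma_i|\le2K^{-3.5}|w_m|^{-2}$. Finally, $|w_m|\ge\frac12(L/2)^l$.
\end{proof}

\begin{lemm}\label{porous}
Let $j,j'\in[10,0.03n]$ be respectively calm and backward calm at $t_0\in E$. Assume that the ratio of $|w_j(t_0)|$ and $|w_{-j'}(t_0)|$ lies in $[K^{-0.6},K^{0.6}]$, and let $W$ be the larger of the two. Then for some $l\in\{8,51\}$ the set
\[
\{t\in E:\ |t-t_0|\le K^{-l-0.1}/W,\ \ j\text{ is calm and }j'\text{ is backward calm at }t\}
\]
is covered by two intervals of length $O(K^{-l-0.4}/W)$.
\end{lemm}
\begin{proof}
Apply Lemma \ref{convex} to $f$ and to $\check f$, and put $g=g_l+\check g_l$. Then $Lg''\in\kappa+\check\kappa+[2l/3,\,4l]$. If $\kappa+\check\kappa\le-33$ take $l=8$; otherwise take $l=51$. In both cases $|g''|\ge1/L$ on the whole interval.

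Since $W\le K^{0.03n}$, inequality \eqref{match} and Lemma \ref{convex} give $|g|\le\eta$ on our set, with $\eta=O(K^{-2l-1.8}W^{-2})$. As $g$ is convex or concave, $\{|g|\le\eta\}$ consists of at most two intervals. The second difference of $g$ across such an interval shows that its length is at most $4\sqrt{L\eta}$.
\end{proof}

\subsection{Proof of Proposition \ref{fold}}
The \emph{type} of $t\in E$ consists of its calm times, its backward calm times, and the integers $m_i=\lfloor100\log_K|w_i|\rfloor$, $-p\le i\le q$. Since $m_0=0$ and $|m_{i+1}-m_i|\le100$, there are at most $402^n$ types. Fix one.

A \emph{level} is a positive multiple $k$ of $50$ with $k\le0.02n$. Let $j(k)$ be the first $j\ge0$ with $|w_j|\ge K^k$, and $j'(k)$ the first $j'\ge0$ with $|w_{-j'}|\ge K^k$. They depend only on the type. By \eqref{grow}, they lie in $[k,k+6\delta n+1]$. The corresponding lengths lie in $[K^k,K^{k+1})$, so the maps $j(\cdot)$ and $j'(\cdot)$ are injective.

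Keep the level $k$ if $j(k),j(k)+1$ are calm and $j'(k),j'(k)+1$ are backward calm. We discard at most $56000\,\delta n$ levels, so we keep at least $n/5000$.

For a kept level, start from $(j,j')=(j(k),j'(k))$. If $m_j-m_{-j'}>50$, increase $j'$ by one. If $m_{-j'}-m_j>50$, increase $j$ by one. By (C2), the resulting pair satisfies the assumptions of Lemma \ref{porous} at every $t_0$ of our type. Put $\mu_k=\max(m_j,m_{-j'})/100\in[k,k+2)$, so that $K^{\mu_k}\le W<K^{\mu_k+0.01}$.

Split the points of our type into at most $2^n$ classes, according to the values $l_k\in\{8,51\}$ given by Lemma \ref{porous}. Let $E'$ be a class, and put
\[
R_k=K^{-l_k-0.11-\mu_k}.
\]
By Lemma \ref{porous}, the intersection of $E'$ with any interval of length $R_k$ is covered by two intervals of length $K^{-1/4}R_k$. If $k'$ is the next kept level, then $R_{k'}\le K^{-5}R_k$. So this intersection is also covered by intervals of length $R_{k'}$ of total length at most $4K^{-1/4}R_k$.

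Start at the first kept level with a cover of $E'$ of total length at most $3$, and go through all kept levels. We get a cover of total length at most $3(4K^{-1/4})^{n/5000}$. Summing over types and classes gives \eqref{goal}. \qed

\section{Rescaling Lemma}\label{s:resc}

We create a separatrix near the KAM circle and prescribe the return map along it. This return map is a separatrix map in the sense of \cite{Ch79}. We write $\Phi_\cH$ for the time-one map of a Hamiltonian $\cH$.

\subsection{Reduction to one standard-like map}

\begin{lemm}\label{henon}
There are a compactly supported $\Psi\in C^\infty(\R)$ and a closed disc $\mathbb B$ such that every symplectic embedding of $\mathbb B$ which is $C^4$-close to
\[
G_\Psi(X,Y)=\big(X+Y,\ Y+\Psi'(X+Y)\big)
\]
has a renormalized iteration in $\cO$.
\end{lemm}
\begin{proof}
Put $H_\psi(x,y)=(y,-x+\psi(y))$. By \cite[Theorem 2]{Tu03}, every symplectic $C^\infty$-embedding $\D\to\R^2$ is a $C^4$-limit of compositions of such maps with smooth $\psi$. So $H_{\psi_m}\circ\dots\circ H_{\psi_1}|_\D\in\cO$ for some $\psi_1,\dots,\psi_m$.

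Let $(-R,R)^2$ contain $\D$ and its images under all partial compositions. Put $c_i=3Ri$ for $1\le i\le m$, $c_0=c_m$ and $c_{m+1}=c_1$. Take a smooth $\psi$ with $\psi(c_i+y)=c_{i-1}+c_{i+1}+\psi_i(y)$ for $|y|\le R$ and $1\le i\le m$. Then
\[
H_\psi\big((c_{i-1},c_i)+(x,y)\big)=(c_i,c_{i+1})+H_{\psi_i}(x,y)\qquad\text{for }|y|\le R .
\]
So $H_\psi^m$ on $(c_0,c_1)+\D$ is conjugate by a translation to our composition.

In the coordinates $(x,y)=(X,X+Y)$, the map $G_\Psi$ is $H_{2y+\Psi'(y)}$. Choose $\Psi$ with $2y+\Psi'(y)=\psi(y)$ on the intervals $[c_i-R,c_i+R]$, and take $\mathbb B$ large. We conclude since $\cO$ is open.
\end{proof}

\subsection{Creation of a separatrix}
Take $\cA'$ as in (K3), so small that the circles stay in $U$, and let $\cA$ be a compact neighborhood of $a_0$ in its interior. Fix $k$. We make three perturbations, each arbitrarily $C^k$-small jointly in the point and in $a\in\cA'$. Each is a composition on the left with a map supported in a thin annulus around the circle, and has the same effect on the return map $F_a=f_a^m$. These maps are given by generating functions or Hamiltonians, so at the end they can be cut off in $a$ outside $\cA$.

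Use (K3) with $\nu=k+2$, and let $R_\alpha(\theta,I)=(\theta+\alpha,I)$. We may assume that $N_a''(0)>0$, after replacing $I$ by $-I$; this only changes the sign of the Jacobian of the chart. The map $R_\alpha\circ\Phi_{N_a}\circ F_a^{-1}$ is the identity up to $O(I^\nu)$. So it is exact, with a generating function which is $O(I^\nu)$. Multiply this function by a bump function of $I/\rho$. The result has $C^{k+1}$-norm $O(\rho)$. Thus, after a first perturbation, $F_a=R_\alpha\circ\Phi_{N_a}$ on some annulus around $I=0$.

Take an irreducible fraction $p/q$ close to $\alpha$, and then a small $\mu>0$. Cutting off a generating function again, we arrange that on a smaller annulus, independent of $p/q$ and $\mu$,
\[
F_a=R_{p/q}\circ\Phi_{\cH_a},\qquad\cH_a(\theta,I)=N_a(I)-\mu\sin^2(\pi q\theta).
\]
The zero level of $\cH_a$ consists of $q$ saddles and the separatrices joining them. For small $E>0$, the set $\{\cH_a=E,\ I>0\}$ is a closed orbit of the flow. From now on $p$, $q$ and $\mu$ are fixed.

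\subsection{Passage near the saddle}\label{ss:saddle}
Let $T_a(E)$ be the time that this orbit takes to advance $\theta$ by $1/q$. We claim that, as $s\to+\infty$,
\begin{equation}\label{period}
T_a(e^{-s})=\tau(a)s+\tau_1(a)+O(e^{-s/2}),
\end{equation}
where $\tau>0$ and $\tau_1$ are smooth, and the bound on the remainder holds for each of its derivatives in $(a,s)$.

By the Morse lemma with parameters, there are coordinates $(u,v)$ near a saddle in which $\cH_a=uv$, and in which our orbit crosses a box $(0,c]^2$. The time spent outside the box is smooth in $(a,E)$ up to $E=0$. The time spent inside is $\int_{E/c}^c\varrho_a(u,E/u)\,du/u$, where $\varrho_a>0$ is the density of the area. Write
\[
\varrho_a=\tau(a)+u\varrho_1(a,u)+v\varrho_2(a,v)+uv\varrho_3(a,u,v).
\]
The first term contributes $\tau(a)(s+2\log c)$. The next two contribute smooth functions of $(a,E)$. The last contributes $O(se^{-s})$, with all derivatives in $(a,s)$. This proves \eqref{period}.

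For large $n$, define $E_n(a)=e^{-s_n(a)}$ by $T_a(E_n(a))=n$. By \eqref{period}, $s_n\sim n/\tau$, and each derivative of $s_n$ in $a$ grows at most polynomially in $n$. Hence
\begin{equation}\label{En}
E_n\to0\quad\text{in }C^\infty(\cA').
\end{equation}

\subsection{The return map}\label{ss:return}
We drop the index $a$. Take a short transversal to one separatrix in $\{I>0\}$, and let $t$ be the time of the flow counted from it. Together with the energy $E$, this gives symplectic coordinates on a flow box
\[
\mathcal W=\{|t|<1/4,\ |E|<E_0\}.
\]
On the closed orbit of energy $E>0$, the time $t$ is defined modulo $qT(E)$, and $F$ acts by $t\mapsto t+1+pT(E)$.

Let $n$ be large with $np\equiv-1\pmod q$. Assume that $|t|<1/8$ and $|T(E)-n|<1/8$. For $0<i<n$, the point $F^i(t,E)$ has time coordinate $t+i$ modulo $T(E)$, so it lies outside $\mathcal W$. Moreover,
\[
F^n(t,E)=(t+n-T(E),\,E)\in\mathcal W .
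\]
For small $\eta>0$, rescale by
\[
t=\eta X,\qquad E=E_n(1+\eta Y/\tau).
\]
This change has constant Jacobian. By \eqref{period}, as $n\to\infty$ the rescaled map $F^n$ converges to
\[
(X,Y)\mapsto\Big(X+\frac\tau\eta\log\big(1+\frac{\eta Y}\tau\big),\ Y\Big)
\]
in $C^4(\mathbb B)$, uniformly in $a$. As $\eta\to0$, this map tends to $(X,Y)\mapsto(X+Y,Y)$.

Let $\xi(E)$ be a bump function supported in $(-E_0,E_0)$ and equal to $1$ near $0$. Put
\[
V(t,E)=-\frac{\eta^2}\tau\,\Psi(t/\eta)\,\xi(E).
\]
For small $\eta$, this function is supported in $\mathcal W$. In the rescaled coordinates, on any given bounded set and for large $n$, the map $\Phi_{E_nV}$ is $(X,Y)\mapsto(X,Y+\Psi'(X))$.

Fix $\eta$ small. For all large $n$ as above, the rescaled map
\[
(\Phi_{E_nV}\circ F)^n=\Phi_{E_nV}\circ F^n
\]
is then as $C^4$-close to $G_\Psi$ on $\mathbb B$ as Lemma \ref{henon} requires, for every $a\in\cA'$. The function $V$ does not depend on $n$. So, by \eqref{En}, the third perturbation $\Phi_{E_nV}$ tends to the identity in $C^\infty$, jointly with the parameter. This proves the Rescaling Lemma. \qed

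\subsection{Proof of Theorem \ref{ana}}
Take
\[
\cH=\mu\,(1-x^2-y^2)(x^2-y^2-2x^3),\qquad F=\Phi_\cH .
\]
The map $F$ preserves $\D$. Fix $\mu>0$ so small that $F$ is holomorphic and as close to the identity as we wish on the complex ball of radius $R$. The origin $O$ is a saddle with a homoclinic loop $y^2=x^2(1-2x)$, $0\le x\le1/2$. For small $E>0$ there is a closed orbit of energy $E$ just inside the loop. So Sections \ref{ss:saddle} and \ref{ss:return} apply, with $q=1$ and $p=0$. Fix the rescaling and $V$ as there, leaving some margin in the condition of Lemma \ref{henon}.

Let $\tilde V$ be a polynomial divisible by $1-x^2-y^2$ with $\|\tilde V-V\|_{C^6(\D)}\le\nu$. It exists for every $\nu>0$, because $V$ is supported in the open disc. We claim that replacing $V$ by $\tilde V$ changes the rescaled $n$-th iterate by $O(\nu)$ in $C^4(\mathbb B)$, uniformly in $n$.

Use the coordinates $t\in[-1,n+1]$ and $\zeta=E/E_n\in[1/2,2]$, unrolled along the closed orbits. In them, $F$ is the translation $t\mapsto t+1$, and $\Phi_{E_n\tilde V}$ is the time-one map of $\tilde V$ for the form $dt\wedge d\zeta$. Let us show that
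\begin{equation}\label{decay}
\text{the derivatives of $\tilde V-V$ in $(t,\zeta)$ of orders $1$ to $6$ are }O\big(\nu\,\mathrm{dist}(\cdot,O)\big).
\end{equation}
Away from $O$, either $t$ or $t-T(E)$ is bounded, and \eqref{decay} follows from \eqref{period}. Near $O$, use Moser's normal form \cite{Mo56}. It gives symplectic coordinates in which $uv=J(E)$, with $J$ smooth and $J(0)=0\neq J'(0)$, and in which the flow is linear on each level. Thus
\[
\log v=\gamma_0(E)-\gamma_1(E)\,t,\qquad\log u=\log J(E)-\log v,
\]
with smooth $\gamma_0,\gamma_1$ and $\gamma_1(0)\ne0$. Since $\partial_\zeta=E_n\partial_E$ and $nE_n\to0$, the derivatives of $\log u$ and $\log v$ in $(t,\zeta)$ are bounded uniformly in $n$. So the derivatives of $u$ and $v$ are $O(u)$ and $O(v)$, which gives \eqref{decay}.

The distances to $O$ at the $n$ successive steps are dominated by two geometric sequences, so their sum is bounded. Hence the first $n-1$ kicks differ from the identity by amounts whose $C^4$-norms add up to $O(\nu)$. The last kick differs from that of $V$ by $O(\nu)$. The maps in between are translations, so the claim follows.

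Fix $\nu$ small. By Lemma \ref{henon} and Remark \ref{rob}, the analytic diffeomorphism $\Phi_{E_n\tilde V}\circ F$ of $\D$ has robustly positive entropy for all large $n$. Since $\tilde V$ is a fixed polynomial and $E_n\to0$, this map converges to $F$ uniformly on the complex ball of radius $R$. \qed

\begin{thebibliography}{GTS07}

\bibitem[As17]{As17} M. Asaoka, Abundance of fast growth of the number of periodic points in 2-dimensional area-preserving dynamics, \emph{Comm. Math. Phys.} 356 (2017).

\bibitem[BC91]{BC91} M. Benedicks and L. Carleson, The dynamics of the H\'enon map, \emph{Ann. of Math.} 133 (1991).

\bibitem[Be21]{Be21} P. Berger, Coexistence of chaotic and elliptic behaviors among analytic, symplectic diffeomorphisms of any surface, arXiv:2105.08354.

\bibitem[BT19]{BT19} P. Berger and D. Turaev, On Herman's positive entropy conjecture, \emph{Adv. Math.} 349 (2019); arXiv:1704.02473, with a corrigendum.

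\bibitem[Boc02]{Bo02} J. Bochi, Genericity of zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 22 (2002).

\bibitem[Bos86]{Bo86} J.-B. Bost, Tores invariants des syst\`emes dynamiques hamiltoniens, S\'eminaire Bourbaki, \emph{Ast\'erisque} 133--134 (1986).

\bibitem[Ch79]{Ch79} B. V. Chirikov, A universal instability of many-dimensional oscillator systems, \emph{Phys. Rep.} 52 (1979).

\bibitem[DM90]{DM90} B. Dacorogna and J. Moser, On a partial differential equation involving the Jacobian determinant, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990).

\bibitem[GT10]{GT10} V. Gelfreich and D. Turaev, Universal dynamics in a neighborhood of a generic elliptic periodic point, \emph{Regul. Chaotic Dyn.} 15 (2010).

\bibitem[GTS07]{GST07} S. Gonchenko, D. Turaev and L. Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps, \emph{Nonlinearity} 20 (2007).

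\bibitem[He83]{He83} M. Herman, Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, vol.~1, \emph{Ast\'erisque} 103--104 (1983).

\bibitem[He98]{He98} M. Herman, Some open problems in dynamical systems, \emph{Proceedings of the ICM}, Berlin, 1998, vol.~II.

\bibitem[HK90]{HK90} S. Hurder and A. Katok, Differentiability, rigidity and Godbillon--Vey classes for Anosov flows, \emph{Publ. Math. IH\'ES} 72 (1990).

\bibitem[Ka79]{Ka79} A. Katok, Bernoulli diffeomorphisms on surfaces, \emph{Ann. of Math.} 110 (1979).

\bibitem[Mo56]{Mo56} J. Moser, The analytic invariants of an area-preserving mapping near a hyperbolic fixed point, \emph{Comm. Pure Appl. Math.} 9 (1956).

\bibitem[Mo62]{Mo62} J. Moser, On invariant curves of area-preserving mappings of an annulus, \emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1962).

\bibitem[OA26]{OA26} OpenAI, Positive metric entropy for the standard map at large parameters, preprint, September 2026, \url{https://github.com/openai/math}.

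\bibitem[Pe77]{Pe77} Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977).

\bibitem[Pr82]{Pr82} F. Przytycki, Examples of conservative diffeomorphisms of the two-dimensional torus with coexistence of elliptic and stochastic behaviour, \emph{Ergodic Theory Dynam. Systems} 2 (1982).

\bibitem[Sl26]{Sl26} S. Slijep\v cevi\'c, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361.

\bibitem[Tu03]{Tu03} D. Turaev, Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps, \emph{Nonlinearity} 16 (2003).

\end{thebibliography}
\end{document}
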